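\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\map}{\dasharrow}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title{K-inequalities and derived categories of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
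We show that every birational class of threefolds contains smooth projective varieties $X$ and $Y$ such that $K_X\geq K_Y$, but the derived category of $Y$ does not embed into that of $X$. Thus Kawamata's DK-hypothesis for inequalities fails in dimension 3, the lowest possible dimension. The same examples are not connected by divisorial contractions, flips and flops.
\end{abstract}

\maketitle

The derived category of a variety is expected to get smaller whenever its canonical class does. This principle goes back to Bondal and Orlov \cite{BO95, BO02}. Kawamata turned it into a precise conjecture, the {\it DK-hypothesis} \cite{Kaw02, Kaw18}. For birational, smooth, projective varieties it predicts that an equality of canonical divisors implies an equivalence of derived categories, and that an inequality implies a fully faithful embedding.

Embeddings are known for smooth blow-ups \cite{Orl92}, which settles the case of surfaces, for standard flips \cite{BO95} and, in a version for stacks, for toric flips and divisorial contractions \cite{Kaw05}. For threefolds the half about equalities is a theorem: such a map is a composite of flops, and flops preserve the derived category \cite{Bri02, Che02, Kaw02}.

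Here we show that the other half is false for threefolds. The obstruction is numerical, so it excludes all functors, whether or not they are related to the birational map. It comes from an elementary question: {\it How many negative eigenvalues does the quadratic form $D\mapsto (K_X\cdot D^2)$ have?}

The statement to be tested is the following.

\begin{ques}[DK-hypothesis for inequalities]\label{q1}
Let $X\map Y$ be a birational map of smooth, projective varieties such that $X\geq_K Y$. Is there a fully faithful functor $D^b(Y)\to D^b(X)$?
\end{ques}

\begin{notation}\label{not}
We work over $\CC$. Our references are \cite{KM98} for birational geometry and \cite{CLS11} for toric varieties. The bounded derived category of coherent sheaves on $X$ is denoted by $D^b(X)$. Functors are exact and $\CC$-linear.

Let $X\map Y$ be a proper birational map of normal, $\QQ$-Gorenstein varieties, with a common resolution $p:W\to X$, $q:W\to Y$. Define $K_X$ and $K_Y$ by the same rational form. We write $X\geq_K Y$ if $p^*K_X-q^*K_Y$ is effective; see \cite{Wan02} for this ordering. If $X$ and $Y$ are proper over a common base, the condition is \'etale local on the base.

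For a simplicial toric variety $X$, let $A_X$ be the function that is linear on each cone and equals $1$ on the primitive generators of the rays. Its values at primitive lattice points are the log discrepancies of the toric divisors over $X$. So, for two fans with the same support,
$$
X\geq_K Y \quad\Leftrightarrow\quad A_X\leq A_Y.
\eqno{(\ref{not}.1)}
$$
\end{notation}

The natural approach to Question \ref{q1}, see \cite{Kaw18}, is to break the map into elementary pieces. This raises a second problem.

\begin{ques}\label{q2}
If $X\geq_K Y$, can one get from $X$ to $Y$ by divisorial contractions, flips and flops of $\QQ$-factorial, projective varieties?
\end{ques}

Our first example consists of two $\PP^1$-bundles.

\begin{exmp}\label{toric.exmp}
Let $S$ be a smooth, projective, toric surface with $(K_S^2)=-1$. Blow up a torus fixed point, and then a torus fixed point on the exceptional curve. We get $S'\to S$ with exceptional curves $e_1, e_2$ such that
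$$
(e_1^2)=-2,\quad (e_2^2)=-1,\quad (e_1\cdot e_2)=1 \qtq{and} K_{S'/S}=e_1+2e_2.
$$
Set $L:=2e_2-e_1$, so $(L^2)=-10$, and consider
$$
X:=\PP_{S'}\bigl(\OO\oplus \OO(L)\bigr) \qtq{and} Y:=S\times \PP^1.
$$

(\ref{toric.exmp}.1) We claim that $X\geq_K Y$. Let $\eta$ be the piecewise linear function on the fan of $S'$ whose values on the ray generators $w$ are the coefficients of $L$. The fan of $X$ has rays $(0,\pm 1)$ and $\bigl(w,\eta(w)\bigr)$. Since $-K_{S'/S}\leq L\leq K_{S'/S}$, we have $|\eta|\leq A_S-A_{S'}$. Therefore
$$
A_X(w,h)=A_{S'}(w)+|h-\eta(w)|\leq A_S(w)+|h|=A_Y(w,h).
$$

(\ref{toric.exmp}.2) Let $Z=\PP_R\bigl(\OO\oplus \OO(N)\bigr)$, where $N$ is a divisor on a smooth, projective surface $R$. The class $\xi:=-\frac12K_{Z/R}$ is the average of two disjoint sections whose difference is the pull-back of $N$. Thus $\xi^2=\frac14N^2$, and for $b\in \RR$ and $B\in N^1(R)$ we get
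$$
\bigl(K_Z\cdot (b\xi+B)^2\bigr)=-2\bigl(B-\tfrac{b}{2}K_R\bigr)^2+\tfrac{b^2}{2}\bigl((K_R^2)-(N^2)\bigr).
$$
By the Hodge index theorem, the first summand contributes exactly one negative eigenvalue. The number $(K_R^2)-(N^2)$ equals $-1$ for $Y$ and $7$ for $X$. So the form has 2 negative eigenvalues for $Y$, but only 1 for $X$.
\end{exmp}

We will see that such a drop is incompatible with a positive answer to either question.

\begin{defn}\label{nu.defn}
The {\it negative index} of a real quadratic form, possibly degenerate, is the largest dimension of a subspace on which it is negative definite. Let $X$ be a normal, $\QQ$-factorial, projective threefold and $N^1(X)$ its real N\'eron--Severi space. Set
$$
Q_X(D):=(K_X\cdot D^2)\qtq{for} D\in N^1(X),
$$
and let $\nu(X)$ be the negative index of $Q_X$.
\end{defn}

The main result says that the behavior seen in Example \ref{toric.exmp} can be produced over any point of any threefold.

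\begin{thm}\label{main.thm}
Let $V$ be a smooth, projective threefold and $v_1,\dots, v_m\in V$ distinct points. There are smooth, projective threefolds $X, Y$ and birational morphisms $X\to V\leftarrow Y$, both isomorphisms over $V\setminus\{v_1,\dots,v_m\}$, such that
$$
X\geq_K Y,\qquad \nu(Y)=\nu(V)+5m \qtq{and} \nu(X)\leq \nu(V)+4m.
$$
\end{thm}

\begin{rem}
The threefold $Y$ is obtained from $V$ by blowing up points and smooth curves, and $V$ may be rational, Calabi--Yau or of general type.

On the other hand, we can not have $K_Y$ nef. In that case a minimal model of $X$ is connected to $Y$ by flops \cite{Kol89}, so $\nu(X)\geq \nu(Y)$ by Lemma \ref{mono.lem}. Thus we say nothing about the conjecture of \cite{BO02} that minimal models have the smallest derived category.
\end{rem}

\begin{thm}\label{dk.thm}
Let $X, Y$ be smooth, projective threefolds with $\nu(X)<\nu(Y)$. Then
\begin{enumerate}
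\item there is no fully faithful functor $D^b(Y)\to D^b(X)$, and
\item no sequence of divisorial contractions, flips and flops of $\QQ$-factorial, projective threefolds leads from $X$ to $Y$.
\end{enumerate}
In particular, Questions \ref{q1} and \ref{q2} have negative answers in every birational class of threefolds, and also for toric threefolds.
\end{thm}

Proof. We use the quadratic form $a\mapsto \chi(a,a)$ on $K_0(X)\otimes\RR$, where $\chi$ is the Euler pairing. (For surfaces, the relation between the Euler pairing and the N\'eron--Severi lattice is a familiar tool; see \cite{Kuz17, Via17}.) If $a$ has rank $r$, then
$\ch(a^\vee)\ch(a)=r^2+\bigl(2r\ch_2(a)-c_1(a)^2\bigr)$, so Riemann--Roch gives
$$
\chi(a,a)=r^2\chi(\OO_X)-ru+\tfrac12 Q_X\bigl(c_1(a)\bigr),\qtq{where} u:=\bigl(K_X\cdot \ch_2(a)\bigr).
\eqno{(\ref{dk.thm}.3)}
$$
The first two terms define a form of signature $(1,1)$ in $r,u$. Hence the negative index of $\chi$ is at most $\nu(X)+1$. If $K_X\not\equiv 0$, then the classes of line bundles and of curves show that $a\mapsto \bigl(r,u,c_1(a)\bigr)$ maps onto $\RR^2\oplus N^1(X)$, and the negative index equals $\nu(X)+1$.

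This last observation applies to $Y$, since $\nu(Y)>0$. A fully faithful functor induces a linear map $K_0(Y)\otimes\RR\to K_0(X)\otimes\RR$ that preserves $\chi$. Such a map is injective on negative definite subspaces, so we would get $\nu(Y)+1\leq \nu(X)+1$. This proves (1).

Claim (2) follows from Lemma \ref{mono.lem} below. The last assertion then follows from Theorem \ref{main.thm} and Example \ref{toric.exmp}. \qed

\medskip

Adding one generator to a vector space raises the negative index by at most 1. So the same argument shows that the embedding can not be rescued by adding a bounded number of objects.

\begin{cor}
Let $X, Y$ be as in Theorem \ref{main.thm}. Let ${\mathcal T}$ be a $\CC$-linear triangulated category in which $\oplus_i\operatorname{Hom}(a,b[i])$ is finite dimensional for all objects $a,b$. Assume that ${\mathcal T}$ is generated, under shifts and cones, by a full triangulated subcategory equivalent to $D^b(X)$ and fewer than $m$ further objects. Then there is no fully faithful functor $D^b(Y)\to {\mathcal T}$. \qed
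\end{cor}

As a preparation for Theorem \ref{main.thm}, we describe how $\nu$ changes under birational maps. In the next two lemmas all threefolds are normal, $\QQ$-factorial and projective.

\begin{lem}\label{morph.lem}
Let $g:W\to X$ be a birational morphism of threefolds with exceptional prime divisors $F_1,\dots,F_r$.
\begin{enumerate}
\item $\nu(X)\leq \nu(W)\leq \nu(X)+r$.
\item If each $g(F_i)$ is a point, then $\nu(W)-\nu(X)$ is the negative index of $Q_W$ on the span of the $F_i$.
\item If $r=1$, $g(F_1)$ is a point, $-F_1$ is $g$-ample and $K_W=g^*K_X+aF_1$ with $a\geq 0$, then $\nu(W)=\nu(X)$.
\end{enumerate}
\end{lem}

Proof. We have $N^1(W)=g^*N^1(X)\oplus\sum_i\RR F_i$, and $Q_W(g^*D)=Q_X(D)$ by the projection formula. This gives (1). If $g(F_i)$ is a point then $(K_W\cdot g^*D\cdot F_i)=0$, so in case (2) the decomposition is orthogonal. In case (3) we have $Q_W(F_1)=a(F_1^3)\geq 0$. \qed

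\begin{lem}\label{mono.lem}
Let $\phi:X\map Y$ be a birational map of threefolds such that $\phi^{-1}$ contracts no divisors. Assume that $(K_X\cdot C)\leq 0$ for every curve $C$ in the indeterminacy locus of $\phi$. Then $\nu(X)\geq \nu(Y)$.

This applies to divisorial contractions, flips and flops.
\end{lem}

Proof. Take a common projective resolution $p:W\to X$, $q:W\to Y$. For an $\RR$-divisor $D$ on $Y$ set
$$
D_X:=p_*q^*D\qtq{and} N:=p^*D_X-q^*D.
$$
Then $N$ is $p$-exceptional and $p(\supp N)$ lies in the indeterminacy locus of $\phi$. Every $p$-exceptional divisor is $q$-exceptional, hence $q_*p^*K_X=K_Y$. Thus
$$
Q_Y(D)=\bigl(p^*K_X\cdot (p^*D_X-N)^2\bigr)=Q_X(D_X)+\bigl(K_X\cdot p_*(N^2)\bigr).
$$
Represent $N^2$ by a 1-cycle on $\supp N$. Then $p_*(N^2)=\sum_i n_iC_i$, where the $C_i$ are the curves in $p(\supp N)$. If $H\subset X$ is a general hyperplane section, then $n_i$ is the self-intersection, on the surface $p^{-1}(H)$, of the part of $N|_{p^{-1}(H)}$ that lies over one point of $H\cap C_i$. So $n_i\leq 0$ by \cite[3.40]{KM98}, and therefore $Q_X(D_X)\leq Q_Y(D)$.

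Since $D\mapsto D_X$ is linear, it maps a space of divisors on which $Q_Y$ is negative definite to a space of the same dimension on which $Q_X$ is negative definite. \qed

\medskip

Next we describe the two modifications of $\Aff^3$ that serve as local models for $X$ and $Y$.

\begin{defn}[The local models]\label{local.defn}
In $\Aff^3$, with coordinates $z_1,z_2,z_3$, consider the plane $\Sigma:=(z_3=0)$ and the line $C:=(z_2=z_3=0)$. Set $t:=(0,1,0)$, $s:=(0,0,1)$ and
$$
\begin{array}{c}
w_0:=(1,0,0),\quad w_1:=(1,1,5),\quad w_2:=(2,3,11),\\[2pt]
w_3:=(1,2,8),\quad w_4:=(0,1,5).
\end{array}
$$
If we delete either the second or the third coordinate, then $w_0,\dots,w_4$ become plane vectors of strictly increasing slope. So the 8 cones
$$
\langle s,w_i,w_{i+1}\rangle\qtq{and}\langle t,w_i,w_{i+1}\rangle\qtq{for} 0\leq i\leq 3
$$
subdivide the positive octant. Let $\pi:T\to \Aff^3$ be the corresponding toric morphism and $D_i\subset T$ the divisor of $w_i$. The divisor of $s$ is the birational transform $\Sigma_T$ of $\Sigma$. The divisors $D_1,D_2,D_3$ map to the origin. Outside the origin, $\pi$ is the blow-up of the ideal $(z_2^5,z_3)$, with exceptional divisor $D_4$.

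The second model $T^\circ\to \Aff^3$ is a composite of 5 smooth blow-ups. First we blow up $C$, and then, 4 times, the intersection of the last exceptional divisor with the birational transform of $\Sigma$. The new rays are $(0,1,j)$ for $1\leq j\leq 5$, and each of them is joined to $w_0$.
\end{defn}

\begin{lem}\label{local.lem}
Using the notation of Definition \ref{local.defn}, set $G:=D_1+4D_2+2D_3$.
\begin{enumerate}
\item $-(21D_1+46D_2+24D_3+D_4)$ is $\pi$-ample.
\item The singular locus of $T$ is disjoint from $\Sigma_T$. It consists of two isolated points, of types $\frac15(1,1,4)$ and $\frac15(1,1,3)$, and of a smooth curve along which $T$ is the product of an $A_4$-singularity and a line.
\item $T\geq_K T^\circ$.
\item $K_T+\Sigma_T=\pi^*(K_{\Aff^3}+\Sigma)+G$.
\item $(G\cdot d^2)\geq 0$ for every $d\in \RR D_1+\RR D_2+\RR D_3$.
\end{enumerate}
\end{lem}

Proof. The compact toric curves correspond to the interior walls of the fan. Here are the walls and their relations; the two vectors that are not on the wall are always on the left hand side.
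$$
\begin{array}{ll@{\qquad}ll}
w_0w_1: & w_0+t+5s=w_1, & sw_1: & w_0+w_2+4s=3w_1,\\
w_1w_2: & 2w_1+t+s=w_2, & sw_2: & w_1+w_3=w_2+2s,\\
w_2w_3: & w_2+t+5s=2w_3, & tw_1: & w_0+5w_2=11w_1+4t,\\
w_3w_4: & t+5s=w_4, & tw_2: & 5w_1+w_3+2t=3w_2,\\
 & & sw_3,\ tw_3: & w_2+w_4=2w_3.
\end{array}
\eqno{(\ref{local.lem}.6)}
$$
Up to a positive factor, the degrees of the toric divisors on such a curve are the coefficients of the left hand side minus the right hand side \cite[Sec.6.4]{CLS11}. For the divisor in (1) we get $21, 4, 2, 1$ in the first column and $17, 1, 1, 9, 1$ in the second. This proves (1).

Each triple $s,w_i,w_{i+1}$ is a basis of $\ZZ^3$. So $T$ is smooth along $\Sigma_T$, and the type of $\langle t,w_i,w_{i+1}\rangle$ is found by solving the relations in the first column of (\ref{local.lem}.6) for $s$. For $i=0,1,2,3$ we get $\frac15(1,1,-1)$, a smooth cone, $\frac15(1,1,-2)$ and $\frac15(1,0,-1)$. This is (2).

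For a point $(x_1,x_2,x_3)$ of the octant set
$$
\ell_t:=x_1+x_2\qtq{and}\ell_s:=x_1-4x_2+x_3.
$$
The function $A_{T^\circ}$ equals $\ell_t$ if $x_3\leq 5x_2$ and $\ell_s$ if $x_3\geq 5x_2$. That is, $A_{T^\circ}=\max\{\ell_s,\ell_t\}$. The values of $\ell_s$ at $s,w_0,\dots,w_4$ are $1,1,2,1,1,1$, hence $A_T\leq \ell_s$ on the cones $\langle s,w_i,w_{i+1}\rangle$. The values of $\ell_t$ at $t,w_0,\dots,w_4$ are $1,1,2,5,3,1$, hence $A_T\leq \ell_t$ on the other cones. Now (3) follows from (\ref{not}.1). Since $\ell_t$ is the log discrepancy function of the pair $(\Aff^3,\Sigma)$, its values also give (4).

The curves $D_0\cap D_1$ and $D_1\cap D_2$ have intersection number 1 with $\Sigma_T$. So their relations in (\ref{local.lem}.6) show that
$$
(D_0\cdot D_1^2)=-\tfrac15,\quad (D_1^2\cdot D_2)=2\qtq{and} (D_1\cdot D_2^2)=-1.
$$
Furthermore, $D_i\cap D_j=\emptyset$ if $|i-j|\geq 2$, and the divisor of $z_1$ is $D_0+D_1+2D_2+D_3$. Hence $(D_1^3)=\frac15-4$ and $G\sim -D_1-2D_0$. For $d=a_1D_1+a_2D_2+a_3D_3$ we obtain
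$$
(G\cdot d^2)=\tfrac{19}{5}a_1^2-4a_1a_2+a_2^2+\tfrac25a_1^2=\tfrac15a_1^2+(2a_1-a_2)^2,
$$
which proves (5). \qed

\begin{say}[Restriction to the boundary]\label{bdry.say}
The remaining intersection numbers will be computed on $\Sigma_T$. This is the smooth toric surface with rays
$$
(1,0),\ (1,1),\ (2,3),\ (1,2),\ (0,1).
$$
Let $\sigma:\Sigma_T\to \Sigma$ be the restriction of $\pi$ and set $e_i:=D_i|_{\Sigma_T}$. The $\sigma$-exceptional curves $e_1,e_2,e_3$ form a chain with self-intersections $-3,-1,-2$, and $\sigma^*C=e_1+3e_2+2e_3+e_4$. Set
$$
E:=\pi^*\Sigma-\Sigma_T=5D_1+11D_2+8D_3+5D_4\qtq{and} n:=4e_2+2e_3.
$$
Then
$$
E|_{\Sigma_T}=5\sigma^*C-n,\qquad G|_{\Sigma_T}=n+e_1\qtq{and} \bigl(e_1\cdot (n+e_1)\bigr)=1.
\eqno{(\ref{bdry.say}.1)}
$$
By adjunction, the last number is the degree of $K_{\Sigma_T}$ on the $(-3)$-curve $e_1$. Its positivity is what makes $\nu$ drop.
\end{say}

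\begin{defn}[The global models]\label{global.defn}
Let $V$ be a smooth, projective threefold and $v\in V$ a point. Choose a surface $\Sigma_V\subset V$ that has a triple point at $v$, with smooth projectivized tangent cone. Let $\mu:M\to V$ be the blow-up of $v$, with exceptional plane $P$, and let $\Sigma\subset M$ be the birational transform of $\Sigma_V$. Then $C:=\Sigma\cap P$ is a smooth plane cubic, and along $C$ the surface $\Sigma$ is smooth and transversal to $P$. We have
$$
K_M+\Sigma=\mu^*(K_V+\Sigma_V)-P,\quad (P^3)=1,\quad P|_{\Sigma}=C\qtq{and} (P\cdot C)=-3.
\eqno{(\ref{global.defn}.1)}
$$
Pull-backs of $P$ to other models are again denoted by $P$.

To get $Y\to M$, blow up $C$ and then, 4 times, the intersection of the last exceptional divisor with the birational transform of $\Sigma$.

Next pick distinct points $c_1,\dots,c_k\in C$. In a neighborhood of each $c_j$ choose \'etale coordinates $z_1,z_2,z_3$ whose only common zero is $c_j$, such that $P=(z_2=0)$ and $\Sigma=(z_3=0)$. Pull back $T\to \Aff^3$ by these coordinates. Away from $c_j$ the result is the blow-up of the ideal sheaf $\OO_M(-5P)+\OO_M(-\Sigma)$. So we can glue these $k$ pieces to the blow-up of that ideal sheaf on $M\setminus\{c_1,\dots,c_k\}$, and get a proper, birational morphism
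$$
\pi:X_k\to M.
$$
Its exceptional divisors are $D_4$, which dominates $C$, and the divisors $D_{1j},D_{2j},D_{3j}$ over each $c_j$. By (\ref{local.lem}.1), the divisor $-D_4-\sum_j(21D_{1j}+46D_{2j}+24D_{3j})$ is $\pi$-ample, so $X_k$ is projective. It has quotient singularities, hence it is $\QQ$-factorial.

In the same coordinates $Y$ is the pull-back of $T^\circ$. Over the other points of $C$, the map $Y\map X_k$ is the crepant resolution of the $A_4$-singularities, and over $M\setminus C$ it is an isomorphism. Thus (\ref{local.lem}.3) implies that
$$
X_k\geq_K Y.
\eqno{(\ref{global.defn}.2)}
$$
\end{defn}

\begin{lem}\label{Y.lem}
Using the notation of Definition \ref{global.defn}, we have $\nu(Y)=\nu(V)+5$.
\end{lem}

Proof. Let $E_1,\dots,E_5$ be the pull-backs to $Y$ of the exceptional divisors of the 5 blow-ups. Every $\RR$-divisor supported over $v$ can be written uniquely as $D=\alpha P+\sum_i\beta_iE_i$.

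Each center is a copy of $C$ in the birational transform of $\Sigma$. Hence the birational transform $\Sigma_Y\subset Y$ is isomorphic to $\Sigma$, each $E_i$ restricts to $C$ on it, and $K_Y+\Sigma_Y$ is the pull-back of $K_M+\Sigma$. Also, $(P\cdot E_i^2)=-(P\cdot C)=3$, while $(P^2\cdot E_i)=0$ and $(P\cdot E_i\cdot E_j)=0$ for $i\neq j$ by the projection formula. Pull-backs from $V$ are trivial on $\supp D$, so (\ref{global.defn}.1) gives
$$
\textstyle
Q_Y(D)=-(P\cdot D^2)-\bigl(D|_{\Sigma_Y}\bigr)^2=-\alpha^2-3\sum_i\beta_i^2+3\bigl(\alpha+\sum_i\beta_i\bigr)^2.
$$
This form in 6 variables is negative definite on the hyperplane $\alpha+\sum_i\beta_i=0$, and $Q_Y(P)=2$. So its negative index is 5, and (\ref{morph.lem}.2) applies. \qed

\begin{prop}\label{X.prop}
Using the notation of Definition \ref{global.defn}, assume that $k\geq 53$. Then $\nu(X_k)=\nu(V)$.
\end{prop}

Proof. Let $\Sigma'\subset X_k$ be the birational transform of $\Sigma$, with projection $\sigma:\Sigma'\to \Sigma$, and set $E:=\pi^*\Sigma-\Sigma'$. Write $G_j, n_j, e_{1j}$ for the copies of $G,n,e_1$ over $c_j$. Every $\RR$-divisor supported over $v$ has the form
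$$
\textstyle
D=\alpha P+\beta E+\sum_jd_j,\qtq{where} d_j\in \RR D_{1j}+\RR D_{2j}+\RR D_{3j}.
$$
By (\ref{morph.lem}.2) we need to show that $Q_{X_k}(D)\geq 0$. From (\ref{local.lem}.4) and (\ref{global.defn}.1) we get
$$
\textstyle
Q_{X_k}(D)=-(P\cdot D^2)-\bigl(D|_{\Sigma'}\bigr)^2+\sum_j(G_j\cdot D^2).
\eqno{(\ref{X.prop}.1)}
$$
We evaluate the three terms using (\ref{bdry.say}.1). Set $\bar d_j:=d_j|_{\Sigma'}$.

The divisor $P$ is trivial on $\supp d_j$. Since $E$ is $\pi$-exceptional, $(P^2\cdot E)=0$ and
$$
\textstyle
(P\cdot E^2)=-(P\cdot E\cdot \Sigma')=-\bigl(\sigma^*C\cdot (5\sigma^*C-\sum_jn_j)\bigr)=15.
$$
Thus
$$
(P\cdot D^2)=\alpha^2+15\beta^2.
\eqno{(\ref{X.prop}.2)}
$$
Next, $D|_{\Sigma'}=(\alpha+5\beta)\sigma^*C+\sum_j(\bar d_j-\beta n_j)$, and the summands are orthogonal to each other. Hence
$$
\textstyle
\bigl(D|_{\Sigma'}\bigr)^2=-3(\alpha+5\beta)^2+\sum_j(\bar d_j-\beta n_j)^2.
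\eqno{(\ref{X.prop}.3)}
$$
Finally, pull-backs from $M$ are trivial on $\pi^{-1}(c_j)$. So on this fiber $D\equiv d_j-\beta\Sigma'$, and on $\sigma^{-1}(c_j)$ we have $\Sigma'|_{\Sigma'}\equiv n_j$. Therefore
$$
(G_j\cdot D^2)=(G_j\cdot d_j^2)-2\beta\bigl((n_j+e_{1j})\cdot \bar d_j\bigr)+\beta^2\bigl((n_j+e_{1j})\cdot n_j\bigr).
\eqno{(\ref{X.prop}.4)}
$$
Collecting the terms that belong to $c_j$ gives
$$
(G_j\cdot D^2)-(\bar d_j-\beta n_j)^2=(G_j\cdot d_j^2)-(\bar d_j+\beta e_{1j})^2+\beta^2\bigl(e_{1j}\cdot (n_j+e_{1j})\bigr).
$$
On the right, $(G_j\cdot d_j^2)\geq 0$ by (\ref{local.lem}.5), and $(\bar d_j+\beta e_{1j})^2\leq 0$ since this divisor is $\sigma$-exceptional. The last term equals $\beta^2$ by (\ref{bdry.say}.1). So each $c_j$ contributes at least $\beta^2$ to (\ref{X.prop}.1), and
$$
Q_{X_k}(D)\geq 3(\alpha+5\beta)^2-\alpha^2-15\beta^2+k\beta^2=2\alpha^2+30\alpha\beta+(60+k)\beta^2.
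$$
This is non-negative, because $2(60+k)\geq 226>15^2$. \qed

\begin{say}[Proof of Theorem \ref{main.thm}]
Assume first that $m=1$, and take $Y$ and $X_{53}$ as in Definition \ref{global.defn}. It remains to resolve the singularities of $X_{53}$, which are listed in (\ref{local.lem}.2).

At a point of type $\frac1r(1,1,r-1)$, the blow-up with weights $\frac1r(1,1,r-1)$ has discrepancy $\frac1r$ and leaves one point of type $\frac1{r-1}(1,1,r-2)$. So 4 such steps resolve a point of type $\frac15(1,1,4)$. At a point of type $\frac15(1,1,3)$, the blow-up with weights $\frac15(1,1,3)$ is crepant and leaves one point of type $\frac13(1,1,1)$, which is resolved by another crepant blow-up. By (\ref{morph.lem}.3), none of these steps changes $\nu$.

There remains one smooth, irreducible curve of $A_4$-singularities, lying over $C$. Blowing up the reduced singular locus twice gives a crepant resolution with at most 4 exceptional divisors. Let $X$ be the resulting smooth, projective threefold.

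All discrepancies that occurred were non-negative, so $X\geq_K X_{53}\geq_K Y$ by (\ref{global.defn}.2). By (\ref{morph.lem}.1), Proposition \ref{X.prop} and Lemma \ref{Y.lem},
$$
\nu(X)\leq \nu(X_{53})+4=\nu(V)+4\qtq{and} \nu(Y)=\nu(V)+5.
$$

For arbitrary $m$, perform the construction over each $v_i$. Divisors that lie over different points are orthogonal for $Q_X$ and for $Q_Y$. So, by (\ref{morph.lem}.2), the contributions of the $v_i$ to $\nu(X)-\nu(V)$ and to $\nu(Y)-\nu(V)$ add up. \qed
\end{say}

\end{document}
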